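# The order of the persistence probability of a stationary Gaussian field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the persistence probability of every stationary Gaussian field is determined, up to constant factors in the exponent and in the size of the domain, by a capacity and a centred ball probability. We also bound it by a Fredholm determinant. These inequalities give matching bounds in the super-exponential regime, where the spectral measure vanishes at the origin. We prove the lower bound conjectured by Feldheim, Feldheim and Nitzan and identify the leading constant. We also find the rates for unbounded spectra, and the exact constant for sequences whose spectrum is an arc with a gap at the origin.

## 1. The problem and previous results

Let $f\not\equiv0$ be a continuous centred stationary Gaussian field on $\mathbb G=\mathbb R^d$ or $\mathbb Z^d$. Its spectral measure $\rho$ is a symmetric measure on $\mathbb R^d$ or $[-\pi,\pi]^d$, of total mass $\sigma^2$. Write $dm=d\lambda/(2\pi)^d$, and let $w\,dm$ be the absolutely continuous part $\rho_{ac}$. Let $B_r=\{|\lambda|\le r\}$ and $Q_T=[0,T]^d\cap\mathbb G$. Put
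$$\theta(A)=-\log\mathbb P(f\ge0\text{ on }A),\qquad \theta(T)=\theta(Q_T).$$

Slepian [S] asked how $\theta(T)$ can grow, and which features of the covariance determine its growth. The best previous answers, for $\rho_{ac}\neq0$ and under mild further hypotheses, are as follows. In the first three items $\rho(B_r)\asymp r^{d+\alpha}$ as $r\to0$.

* **$\alpha<0$.** The order $T^{d+\alpha}\log T$ was found for $d=1$ in [DM, FFN]. Feldheim, Feldheim and Muirhead [FFM2] obtained exact asymptotics in all dimensions.
* **$\alpha=0$.** For $d=1$ the order is $T$ [FF, FFN]. Feldheim, Feldheim and Mukherjee [FFM1] proved that $\theta(T)/T$ converges when $\rho$ has a positive density at $0$.
* **$\alpha>0$, $d=1$.** Feldheim, Feldheim and Nitzan [FFN] proved $\theta(T)\ge cT\log T$, with a matching bound only on $\mathbb Z$. They conjectured a matching bound on $\mathbb R$ for compactly supported $\rho$ (§1.2). They also suggested that for such $\rho$ the order of $\theta$ depends only on $\rho$ near $0$ (§2.3).
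* **Heavy spectral tails, $d=1$.** Suppose $w\gtrsim|\lambda|^{-\beta}$ at infinity. Then [FFN] gives $\theta(T)\ge cT^{1+2/\beta}\log T$ if $\int\lambda^{-4}d\rho<\infty$, and $\theta(T)\ge e^{cT}$ if $\rho$ has a gap at $0$. No matching bounds are given.
* **Spectral gap and compact spectrum.** For $d=1$, $\theta(T)\asymp T^2$ [KK, FFN, FFJNN]. In dimension $d$, the order $T^{2d}$ is predicted in [FFM2, §1].

Hegde [H] recently bounded the related cost of having no critical points in dimension $d\ge2$, up to logarithmic factors.

Our approach comes from the work of Dembo, Ding and Yan [DDY] on unstable auto-regressive sequences. They apply a filter with non-negative coefficients, which preserves positivity and removes the oscillating modes. They also analyse persistence as the event that the non-oscillating mode rises above an envelope within which the other modes stay. We show that this strategy is optimal, up to constants, for *every* stationary Gaussian field. The new step is to obtain an envelope by symmetrisation and then apply the non-negative filter to that envelope. Non-negative filters also appear in [FFJNN, FFM1].

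## 2. Results

For a probability measure $\nu$, let $\mathcal E(\nu)=\operatorname{Var}\int f\,d\nu=\int|\hat\nu|^2d\rho$. For non-empty compact $A,D\subset\mathbb G$ define
$$\operatorname{Cap}(A)=\Big(\min_{\nu\text{ on }A}\mathcal E(\nu)\Big)^{-1},\qquad \varphi(\ell,D)=-\log\mathbb P\big(\sup_D|f|\le\ell\big),$$
$$\Psi(A,D)=\inf_{\ell>0}\Big\{\tfrac12\ell^2\operatorname{Cap}(A)+\varphi(\ell,D)\Big\}.$$
We write $T$ for $Q_T$ in these functions, and set
$$\Psi(T)=\Psi(Q_T,Q_T),\qquad s_T=\frac{\operatorname{Cap}(T)}{T^d},\qquad S(s)=\frac12\int\log(1+sw)\,dm .$$
Constants $c,C>0$ may depend on $\rho$ and on fixed parameters, but not on $T$.

**Theorem 1 (no spectral assumptions).** For all $A$ and $D$,
$$\theta(A)\le\Psi(A,A),\qquad \theta(A+D)\ge\tfrac12\Psi(A,D).\tag{1}$$
In particular,
$$\theta(T)\le\Psi(T)\le2\,\theta(2T).$$
Moreover, if $\mu$ is a probability measure on $D$ and $K_\mu$ is the covariance operator on $L^2(\mu)$, then
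$$\theta(A+D)\ge\tfrac12\log\det\big(I+\operatorname{Cap}(A)K_\mu\big).\tag{2}$$

The first inequality in (1) is the usual lifting bound; compare [FFN, FFM2]. The two lower bounds on $\theta$ are new.

**Corollary.** Let $\mathbb G=\mathbb Z^d$ and $N=|Q_T|$, and let $\Gamma$ be the covariance matrix on $Q_T$. Put $\Delta(T)=\frac12\log\det(I+\operatorname{Cap}(T)\Gamma/N)$. Then, with an absolute constant $C$,
$$\Delta(T/2)\le\theta(T)\le\Delta(T)+C\sqrt{N\Delta(T)}.$$
Hence $\liminf\theta(T)/T^d>0$ if and only if $\liminf\Delta(T)/T^d>0$.

This criterion includes purely singular $\rho$, for which [FFM1] notes that no condition was known.

Let $g(s)=\log(1+s)+s\log(1+1/s)$. This function is increasing and concave, with $g(0+)=0$.

**Theorem 2 (compact spectrum, arbitrary behaviour at the origin).** Suppose that $\rho$ has compact support, as it always does on $\mathbb Z^d$, and that $\rho_{ac}\ne0$. For every $\varepsilon\in(0,1)$ and all large $T$,
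$$c_\varepsilon T^dg(s_{(1-\varepsilon)T})\le\theta(T)\le CT^dg(s_T).$$
Consequently:

* **(a)** If $\rho'$ is another such measure and $\rho'\le C\rho$ near $0$, then $\theta_{\rho'}((1+\varepsilon)T)\ge c_\varepsilon\theta_\rho(T)$ for large $T$.
* **(b)** If $0\notin\operatorname{supp}\rho$, then $\theta(T)\asymp T^{d+1}$.
* **(c)** If $\rho$ has a density comparable to $\exp(-|\lambda|^{-a})$ near $0$, with $a>0$, then $\theta(T)\asymp T^{d+a/(1+a)}$.

Part (a) is the locality suggested in [FFN], up to an arbitrarily small dilation. Part (b) shows that the predicted order $T^{2d}$ fails for $d\ge2$.

**Theorem 3 (zeros of finite order).** Suppose that $\rho$ has compact support and $\rho(B_r)=r^{d+\alpha+o(1)}$ as $r\to0$, with $\alpha>0$. Then
$$\frac\alpha2\,m(w>0)\le\liminf\frac{\theta(T)}{T^d\log T}\le\limsup\frac{\theta(T)}{T^d\log T}\le\frac\alpha2\,m(\operatorname{supp}\rho).$$

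This proves the conjectured matching bound. It gives the exact constant whenever $w>0$ almost everywhere on the support. For example, discrete fractional Gaussian noise with $H<\frac12$ has $\theta(T)\sim(\frac12-H)T\log T$.

**Theorem 4 (unbounded spectrum).** Let $\mathbb G=\mathbb R^d$ and $d\rho=w\,dm$ with $w$ bounded. Suppose $w(\lambda)\asymp W(|\lambda|)$ for $|\lambda|\ge R$, where $W>0$ is continuous and $r^{d+\eta}W(r)$ is non-increasing on $[R,\infty)$ for some $\eta>0$.

* **(a)** If $\rho(B_r)\asymp r^{d+\alpha}$ as $r\to0$, with $\alpha>0$, then $\theta(T)\asymp T^dS(T^\alpha)$. For $W(r)=r^{-\beta}$ this reads $\theta(T)\asymp T^{d(1+\alpha/\beta)}$.
* **(b)** If, in addition to the hypothesis of (a), $W(2r)/W(r)\to0$, then $\theta(T)\sim T^dS(T^\alpha)$.
* **(c)** If $d=1$, $w=0$ on $(-\delta,\delta)$ and $w\asymp|\lambda|^{-\beta}$ elsewhere, then $ce^{\delta T/\beta}\le\theta(T)\le CTe^{\delta T/\beta}$ for large $T$.

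For example, applying (b) to the derivative shows that the process with covariance $e^{-t^2/2}$ is monotone on $[0,T]$ with probability $\exp\big(-(\frac4{3\pi}+o(1))T(\log T)^{3/2}\big)$.

**Theorem 5 (exact constant for a spectral gap).** Let $\mathbb G=\mathbb Z$ and $0<\delta<\pi$. Suppose that $\rho$ is supported on $\{\delta\le|\lambda|\le\pi\}$ and that $w>0$ almost everywhere there. Then
$$\lim_{n\to\infty}\frac{\theta(n)}{n^2}=\frac{\pi-\delta}4\tan\frac\delta2-\frac12\log\cos\frac\delta2 .$$

We do not identify leading constants in Theorem 2, or for power-law tails.

### Standard tools

Besides Gaussian concentration and textbook analysis, we use the following results.

* **Prékopa [P].** Marginals of log-concave functions are log-concave.
* **Gaussian correlation [R].** For a centred Gaussian measure $\gamma$ and closed symmetric convex sets $K,K'$, we have $\gamma(K\cap K')\ge\gamma(K)\gamma(K')$.
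* **Cameron–Martin shift.** If $K=-K$, then $\gamma(K+h)\ge e^{-\|h\|^2/2}\gamma(K)$, where $\|h\|$ is the Cameron–Martin norm.
* **Remez inequality [BG].** If $E$ is a measurable subset of a convex body $V\subset\mathbb R^d$ and $p$ is a real polynomial of degree at most $n$, then $\sup_V|p|\le(4d|V|/|E|)^n\sup_E|p|$.

For a standard normal $Z$, put $\omega(u)=-\log\mathbb P(|Z|\le u)$. For all $u>0$,
$$\max\{\log(1/u),\,ce^{-u^2}\}\le\omega(u)\le Cu^{-2}.$$

## 3. Proof of Theorem 1

The energy $\mathcal E$ is weakly continuous, so it has a minimiser $\nu_*$ on $A$. If $\mathcal E(\nu_*)=0$, then $\int f\,d\nu_*=0$ almost surely. Persistence then forces $f$ to vanish at a fixed point of $\operatorname{supp}\nu_*$. So $\theta(A)=\theta(A+D)=\infty$, and all claims hold. Assume from now on that $\operatorname{Cap}(A)<\infty$.

**The lifting bound.** Let $h(t)=\operatorname{Cov}(f(t),\int f\,d\nu_*)/\mathcal E(\nu_*)$. Perturbing $\nu_*$ towards $\delta_t$ shows that $h\ge1$ on $A$. Also $\|h\|^2=\operatorname{Cap}(A)$. If $|f-\ell h|\le\ell$ on $A$, then $f\ge0$ there. The shift inequality gives $\theta(A)\le\Psi(A,A)$.

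**Finite-dimensional setting.** For the other two bounds we may assume $\theta(A+D)<\infty$. Take a finitely supported probability measure $\nu$ on $A$ and a non-empty finite set $F\subset D$. Put
$$Y=\operatorname{supp}\nu+F,\qquad p=\mathbb P(f\ge0\text{ on }Y)\ge e^{-\theta(A+D)}.$$
Represent $(f(t))_{t\in Y}$ as $(\langle x,v_t\rangle)_{t\in Y}$, where $x$ has the standard Gaussian law $\gamma$ on a Euclidean space. Stationarity and Cauchy–Schwarz give the filter inequality
$$\sum_a\nu(a)\langle z,v_{a+t}\rangle\le|z|\,\mathcal E(\nu)^{1/2}\qquad\text{for all }z\text{ and all }t\in F.\tag{3}$$
If a probability measure $P$ has mean $z$ and centred translate $\bar P$, then its relative entropy satisfies
$$\mathrm{KL}(P\,|\,\gamma)=\tfrac12|z|^2+\mathrm{KL}(\bar P\,|\,\gamma).\tag{4}$$

**Step 1: finding an envelope.** We use the rotation argument of Milman and Pajor [MP]. If $x,x'$ are independent with law $\gamma$, so are $U=(x+x')/\sqrt2$ and $V=(x-x')/\sqrt2$. Both $\langle x,v_t\rangle$ and $\langle x',v_t\rangle$ are non-negative exactly when $|\langle V,v_t\rangle|\le\langle U,v_t\rangle$. Hence
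$$p^2=\int q\,d\gamma,\qquad q(u)=\mathbb P\big(|f(t)|\le\langle u,v_t\rangle\text{ for all }t\in Y\big).$$
By Prékopa's theorem, $q$ is log-concave. Let $dP=p^{-2}q\,d\gamma$, and let $z$ be the mean of $P$. Jensen's inequality and (4) give
$$2\log p=\int\log q\,dP-\mathrm{KL}(P\,|\,\gamma)\le\log q(z)-\tfrac12|z|^2.\tag{5}$$

**Step 2: flattening the envelope.** Put $h(t)=\langle z,v_t\rangle$. The function
$$\psi(y)=\mathbb P(|f(t)|\le y_t\text{ for all }t\in F),\qquad y\in\mathbb R^F,$$
is log-concave and non-decreasing in each coordinate. By stationarity, $q(z)\le\psi(h(a+\cdot))$ for every $a\in\operatorname{supp}\nu$. With $\ell=|z|\mathcal E(\nu)^{1/2}$, inequality (3) gives
$$q(z)\le\prod_a\psi(h(a+\cdot))^{\nu(a)}\le\psi\Big(\sum_a\nu(a)h(a+\cdot)\Big)\le e^{-\varphi(\ell,F)}.$$
Together with (5), this yields
$$2\theta(A+D)\ge\frac{\ell^2}{2\mathcal E(\nu)}+\varphi(\ell,F).\tag{6}$$

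Now take $\nu_n\to\nu_*$ weakly, and let $F_n$ increase to a dense subset of $D$. By (6), the corresponding numbers $\ell_n$ stay in a compact subset of $(0,\infty)$. Pass to a subsequence with $\ell_n\to\ell$. For fixed $k$ and $\varepsilon>0$, eventually $\varphi(\ell_n,F_n)\ge\varphi(\ell+\varepsilon,F_k)$. Letting $n\to\infty$, then $k\to\infty$, then $\varepsilon\downarrow0$ proves (1).

**Step 3: the determinant.** Return to the finite setting, and let $\mu$ be a probability measure with support $F$. This time let $P$ be $\gamma$ conditioned on $\langle x,v_t\rangle\ge0$ for all $t\in Y$. Let $z$ be its mean, and put $h(t)=\langle z,v_t\rangle>0$.

Under $P$, the variable $X=\langle x,v_t\rangle$ has a log-concave survival function $G$ with $G(0)=1$. Thus $G(u+v)\le G(u)G(v)$ for $u,v\ge0$. Integrating over $u$ and $v$ gives $\frac12\mathbb E_PX^2\le(\mathbb E_PX)^2$, that is,
$$\operatorname{Var}_P\langle x,v_t\rangle\le h(t)^2.\tag{7}$$

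For $c\in(0,\infty)^F$, define
$$\Phi(c)=-\log\mathbb E\exp\Big(-\frac12\sum_{t\in F}c_tf(t)^2\Big)=\frac12\log\sum_{J\subset F}\det\Gamma_J\prod_{t\in J}c_t ,$$
where $\Gamma_J$ is the covariance matrix on $J$. These minors are non-negative. So $\Phi$ is non-decreasing and convex as a function of $(\log c_t)_{t\in F}$.

Fix $a\in\operatorname{supp}\nu$, and apply the Gibbs inequality
$$\mathrm{KL}(\bar P\,|\,\gamma)\ge-\log\int e^{-V}d\gamma-\int V\,d\bar P$$
to $V(x)=\frac12\sum_tc_t\langle x,v_{a+t}\rangle^2$. Since $\mathrm{KL}(P\,|\,\gamma)=-\log p$, equations (4) and (7) and stationarity give
$$-\log p\ge\tfrac12|z|^2+\Phi(c)-\tfrac12\sum_tc_t\,h(a+t)^2 .$$
Choose $c_t=c_t^a:=\mu(t)|z|^2/h(a+t)^2$. The first and last terms cancel, so $-\log p\ge\Phi(c^a)$ for every $a$. By the arithmetic–geometric mean inequality and (3),
$$\prod_a(c^a_t)^{\nu(a)}\ge\frac{\mu(t)|z|^2}{\big(\sum_a\nu(a)h(a+t)\big)^2}\ge\frac{\mu(t)}{\mathcal E(\nu)}.$$
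Averaging over $a$ and using the convexity and monotonicity of $\Phi$, we obtain
$$e^{-\theta(A+D)}\le\mathbb E\exp\Big(-\frac1{2\mathcal E(\nu)}\int f^2d\mu\Big).$$
Weak approximation and bounded convergence extend this to $\nu=\nu_*$ and arbitrary $\mu$. By the Karhunen–Loève expansion, the right side is then $\det(I+\operatorname{Cap}(A)K_\mu)^{-1/2}$. ∎

## 4. Determinants, capacities and balls

Let $\kappa_1\ge\kappa_2\ge\cdots$ be the eigenvalues of the covariance operator $K_T$ on $L^2(Q_T)$, with Lebesgue or counting measure. The first part of the next lemma is the Berezin–Lieb inequality.

**Lemma 1.** If $\Theta$ is concave and non-decreasing with $\Theta(0)=0$, then $\sum_i\Theta(\kappa_i)\ge|Q_T|\int\Theta(w)\,dm$. Consequently, for $T,U>0$,
$$\theta(T+U)\ge U^dS\big(\operatorname{Cap}(T)/U^d\big).\tag{8}$$

*Proof.* Let $(e_i)$ be an orthonormal eigenbasis. The eigenvalue of $e_i$ is $\int|\hat e_i|^2d\rho\ge\int w|\hat e_i|^2dm$. Also $\int|\hat e_i|^2dm=1$ and $\sum_i|\hat e_i(\lambda)|^2=|Q_T|$. Apply Jensen's inequality and sum over $i$.

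For (8), use (2) with $A=Q_T$ and $\mu$ uniform on $Q_U$. Then use that $|Q_U|\ge U^d$ and that $x\mapsto xS(a/x)$ is non-decreasing. ∎

**Lemma 2.** Let $X$ be a centred Gaussian vector in $\mathbb R^N$ with covariance $\Gamma$. Let $s,\ell>0$ and $\Delta=\frac12\log\det(I+s\Gamma)$. Then, with an absolute constant $C$,
$$-\log\mathbb P(\|X\|_\infty\le\ell)\le\Delta+\frac{C\min(N,\Delta)}{s\ell^2}.$$

*Proof.* Let $d\tilde{\mathbb P}=e^{\Delta-s|X|^2/2}d\mathbb P$, so that $\mathbb P\ge e^{-\Delta}\tilde{\mathbb P}$. Under $\tilde{\mathbb P}$, the vector $X$ is centred Gaussian with covariance $\tilde\Gamma=\Gamma(I+s\Gamma)^{-1}$. Gaussian correlation and $\omega(u)\le Cu^{-2}$ give
$$-\log\tilde{\mathbb P}(\|X\|_\infty\le\ell)\le C\ell^{-2}\operatorname{tr}\tilde\Gamma.$$
Finally, $s\operatorname{tr}\tilde\Gamma\le\min(N,2\Delta)$, because $x/(1+x)\le\min(1,\log(1+x))$. ∎

*Proof of the Corollary.* The lower bound is (2). For the upper bound we may assume $\operatorname{Cap}(T)<\infty$. Use (1) and Lemma 2 with $s=\operatorname{Cap}(T)/N$ and $s\ell^2=\sqrt{\Delta(T)/N}$. ∎

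**Lemma 3.** Let $T\ge1$.

1. $\operatorname{Cap}(T)\le4/\rho(B_{1/(dT)})$.
2. If $p>0$ and $\rho(B_r)\le Cr^p$ for small $r$, then $\operatorname{Cap}(T)\ge cT^p$.
3. For every $r>0$ there is a probability measure $\nu$ on $Q_T$ with $|\hat\nu|\le Ce^{-crT}$ outside $B_r$. Hence $1/\operatorname{Cap}(T)\le\rho(B_r)+Ce^{-crT}$. The constants do not depend on $r$.
4. Suppose $w\ge b>0$ on a set $E\subset B_r$ with $|E|\ge\zeta|B_r|$. Then $\operatorname{Cap}(T)\le e^{C(1+rT)}/(b\,m(E))$, with $C=C(d,\zeta)$. In particular, $\operatorname{Cap}(T)\le e^{CT}$ if $\rho_{ac}\ne0$.

Bounds like parts 1 and 2 also appear in [FFM2].

*Proof.* For any probability measure $\nu$ on $Q_T$, we have $\operatorname{Re}\hat\nu\ge\cos1>\frac12$ on $B_{1/(dT)}$. This proves part 1.

Let $\nu_n$ be the $n$-fold convolution of the uniform measure on $Q_{T/n}$. It is supported on $Q_T$. On the frequency domain,
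$$|\hat\nu_n(\lambda)|\le\min\big\{1,\ (\pi\sqrt d\,n/(T|\lambda|))^n\big\}.$$
For part 2, fix $n>p/2$ and sum over dyadic annuli. For part 3, take $n=\lfloor rT/(e\pi\sqrt d)\rfloor$, or a point mass if this number is $0$.

For part 4, let $\nu$ be any probability measure on $Q_T$. Put $M=8d/\zeta$ and $n=\lceil2eM\sqrt d\,rT\rceil$. The Taylor polynomial $P$ of $\operatorname{Re}\hat\nu$ of degree $n-1$ satisfies $P(0)=1$. On $B_r$,
$$|\operatorname{Re}\hat\nu-P|\le(e\sqrt d\,rT/n)^n\le\tfrac12M^{-n}.$$
By the Remez inequality, $|P|>M^{-n}$ on at least half of $E$. Thus $\mathcal E(\nu)\ge b\,m(E)M^{-2n}/8$. ∎

**Lemma 4.** If $\rho_{ac}\neq0$, then $\varphi(\ell,T)\ge cT^d\omega(C\ell)$ for all $\ell,T>0$.

*Proof.* Put $a=\int\min(w,1)\,dm>0$. Conditioning on $k\le a|Q_T|/2$ values of $f$ subtracts an operator of rank at most $k$ from $K_T$. By the min–max principle and Lemma 1, the remaining covariance operator has trace at least
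$$\sum_{i>k}\kappa_i\ge\sum_i\min(\kappa_i,1)-k\ge a|Q_T|/2 .$$
So some point of $Q_T$ has conditional variance at least $a/2$.

We can therefore choose at least $a|Q_T|/2$ points in succession, each with conditional variance at least $a/2$ given the earlier values. At each of them, the conditional probability that $|f|\le\ell$ is at most $\mathbb P(|Z|\le\ell\sqrt{2/a})$. ∎

The next two lemmas are proved on $\mathbb R^d$. They also hold on $\mathbb Z^d$, since a lattice field is the restriction of the field on $\mathbb R^d$ with the same spectral measure. Their constants depend only on $d$.

**Lemma 5.** Suppose $\operatorname{supp}\rho\subset B_\Lambda$, $\sigma\le\tau$ and $T\Lambda\ge1$. For $u\ge u_0(d)$,
$$\varphi(u\tau,T)\le C(T\Lambda)^de^{-u^2/8}.$$

*Proof.* Rescale so that $\Lambda=1$. Every partial derivative of $f$ has variance at most $\tau^2$. Sobolev's inequality gives $\mathbb E\sup_{[0,1]^d}|f|\le C\tau$. By concentration, $\mathbb P(\sup_{[0,1]^d}|f|>u\tau)\le e^{-u^2/8}\le\frac12$ for $u\ge u_0$. Cover $Q_T$ by unit cubes and use Gaussian correlation. ∎

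**Lemma 6.** Let $T\ge1$, $\varepsilon\in(0,1)$, $\kappa>0$ and $\Lambda\ge\max(1,\kappa)$. Suppose $\Sigma=\operatorname{supp}\rho\subset B_\Lambda$. Put
$$L=(1+2\varepsilon)T,\qquad n=\Big\lfloor\frac{\varepsilon\kappa T}{2e\sqrt d}\Big\rfloor,\qquad \Xi=\Big\{\xi\in\tfrac{2\pi}L\mathbb Z^d:\operatorname{dist}(\xi,\Sigma)\le\kappa\Big\}.$$
Assume $n\ge d+1$ and $\ell\ge\sigma(L\Lambda)^de^{-n}$. Then
$$\varphi(C\ell,T)\le\tfrac12|\Xi|\log(1+\sigma^2/\ell^2)+C(T\Lambda)^d.\tag{9}$$
If $d\rho=w\,dm$ and $w^*(\xi)=\sup_{|\lambda-\xi|\le\kappa}w(\lambda)$, then also
$$\varphi(C\ell,T)\le\tfrac12\sum_{\xi\in\Xi}\log\big(1+\Lambda^dw^*(\xi)/\ell^2\big)+C(T\Lambda)^d.\tag{10}$$

*Proof.* **Periodisation.** We use an Ehrenpreis cutoff. Convolve the indicator of $[-\varepsilon T/2,\,T+\varepsilon T/2]$ with $n$ copies of the uniform density on $[-\varepsilon T/(2n),\,\varepsilon T/(2n)]$. Let $\chi$ be the $d$-fold tensor power of the result. Then $0\le\chi\le1$, $\chi=1$ on $Q_T$, and $\chi$ is supported in a cube of side $L$. Moreover,
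$$|\hat\chi(\xi)|\le L^d\big(\kappa/(e|\xi|)\big)^n.\tag{11}$$

Expand $\chi f$ on that cube as $\sum_\xi c_\xi e^{i\xi\cdot t}$, with $\xi\in\frac{2\pi}L\mathbb Z^d$. Put
$$v_\xi=\mathbb E|c_\xi|^2=L^{-2d}\int|\hat\chi(\xi-\lambda)|^2d\rho(\lambda).$$
Parseval's identity gives $\sum v_\xi\le\sigma^2$. If $d\rho=w\,dm$, then Plancherel's identity and (11) give
$$v_\xi\le L^{-d}w^*(\xi)+\sigma^2e^{-2n}.\tag{12}$$

**The remainder.** Let $\mathcal R=\sum_{\xi\notin\Xi}|c_\xi|$. At most $C(2^jL\Lambda)^d$ frequencies have distance from $\Sigma$ in $(2^j\kappa,2^{j+1}\kappa]$. By (11),
$$\mathbb E\mathcal R\le C\sigma(L\Lambda)^de^{-n}\sum_{j\ge0}2^{j(d-n)}\le C\ell .$$
Thus the series converges absolutely, and the symmetric convex event $\{\mathcal R\le2C\ell\}$ has probability at least $\frac12$.

**The main part.** The real trigonometric polynomial $P=\sum_{\xi\in\Xi}c_\xi e^{i\xi\cdot t}$ has degree at most $M=\lceil L\Lambda/\pi\rceil$ in each variable. Let $X$ be its vector of values on a uniform periodic grid with $N=(7M)^d\le C(T\Lambda)^d$ points. Bernstein's inequality, applied in each variable, gives $\sup|P|\le2^d\|X\|_\infty$.

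The unitary discrete Fourier transform of $X$ has entries $\sqrt N\,c_\xi$ for $\xi\in\Xi$, and zeros elsewhere. Lemma 2 with $s=\ell^{-2}$, followed by Hadamard's determinant inequality in this basis, gives
$$-\log\mathbb P(\|X\|_\infty\le\ell)\le\tfrac12\sum_{\xi\in\Xi}\log(1+Nv_\xi/\ell^2)+CN .$$
By Gaussian correlation, the same bound holds for $\varphi(C\ell,T)$ after enlarging $C$.

To obtain (9), use $\log(1+Nv/\ell^2)\le\log(1+\sigma^2/\ell^2)+Nv/\sigma^2$. To obtain (10), use (12), together with $N\sigma^2e^{-2n}/\ell^2\le C$ and $|\Xi|\le N$. ∎

## 5. Proofs of Theorems 2, 3 and 4

### Proof of Theorem 2

Gaussian correlation gives $\varphi(\ell,T)\le k^d\varphi(\ell,T/k)$ for integers $k\ge1$. So (1), with $A=Q_T$ and $D=Q_{T/k}$, yields
$$\theta(T)\le\Psi(T)\le2k^d\,\theta\big((1+1/k)T\big).\tag{13}$$
It therefore suffices to prove $\Psi(T)\asymp T^dg(s)$, where $s=s_T$.

**Lower bound.** By Lemma 4, $\Psi(T)\ge cT^d\inf_{u>0}\{su^2+\omega(u)\}$.

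* If $s\ge e$, split at $u=s^{-1/4}$. The infimum is at least $\min(\sqrt s,\frac14\log s)$.
* If $s\le1/e$, split at $u^2=\frac12\log(1/s)$. The infimum is at least $\min(\frac s2\log\frac1s,\,c\sqrt s)$.

Both bounds are at least $cg(s)$. Monotonicity in $s$ covers the remaining range.

**Upper bound.** If $s\le1$, use Lemma 5 at the level $\ell=\sigma(u_0+\sqrt{8\log(1/s)})$. This gives $\Psi(T)\le CT^ds\log(e/s)$.

If $s\ge1$, put $\ell=s^{-1/2}$. By Lemma 3(4), $\ell\ge e^{-CT}$. So Lemma 6 applies for large $T$, with $\varepsilon=\frac12$ and sufficiently large constants $\kappa,\Lambda$. Then (9) gives $\Psi(T)\le CT^d\log(es)$. In both cases $\Psi(T)\le CT^dg(s)$.

**(a)** Suppose $\rho'\le C\rho$ on $B_r$. Convolve a $\rho$-optimal measure on $Q_T$ with the measure from Lemma 3(3) on $Q_{\varepsilon T}$. This gives
$$\operatorname{Cap}_{\rho'}((1+\varepsilon)T)\ge c\min\{\operatorname{Cap}_\rho(T),e^{cT}\}.$$
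Since $g$ is concave and $g(s_T)\le CT$, it follows that $g(s'_{(1+\varepsilon)T})\ge cg(s_T)$, where $s'$ refers to $\rho'$. Apply (13) and rename $\varepsilon$.

**(b)** Parts 3 and 4 of Lemma 3 give $\log\operatorname{Cap}(T)\asymp T$.

**(c)** Use the same two parts with $r=T^{-1/(1+a)}$ and $E=B_r\setminus B_{r/2}$. They give $\log\operatorname{Cap}(T)\asymp T^{a/(1+a)}$. ∎

### Proof of Theorem 3

Parts 1 and 2 of Lemma 3 give $s_T=T^{\alpha+o(1)}$. By (8),
$$\theta(T)\ge(1-\varepsilon)^dT^d\,S(\varepsilon^ds_{\varepsilon T}).\tag{14}$$
Fatou's lemma gives $\liminf_{s\to\infty}S(s)/\log s\ge\frac12m(w>0)$. Letting $T\to\infty$ and then $\varepsilon\to0$ proves the lower bound.

For the upper bound, fix small $\varepsilon,\kappa>0$ and put $\ell=s_T^{-1/2}$. Lemma 6 applies for large $T$. Also, for large $T$ we have $|\Xi|\le L^dm(\Sigma+B_{2\kappa})$. Since $\ell^2\operatorname{Cap}(T)=T^d$, equations (1) and (9) give
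$$\limsup\frac{\theta(T)}{T^d\log T}\le\frac\alpha2(1+2\varepsilon)^d\,m(\Sigma+B_{2\kappa}).$$
Let $\varepsilon,\kappa\to0$, using that $\Sigma$ is compact. ∎

### Proof of Theorem 4

Extend $W$ by the constant $W(R)$ on $(-\infty,R]$. Then $W$ is non-increasing and $w(\lambda)\le CW(|\lambda|)$ everywhere. For large $s$, define $\Lambda=\Lambda(s)$ by $W(\Lambda)=1/s$. Then $\Lambda\to\infty$ and $\Lambda^d\le Cs$. The monotonicity assumption gives
$$\rho(|\lambda|>2^j\Lambda)\le C2^{-j\eta}\Lambda^d/s\qquad(j\ge0).\tag{15}$$
Integrating over $R\le|\lambda|\le\Lambda/2$ gives
$$S(s)\ge c\Lambda^d\log\big(1+cW(\Lambda/2)/W(\Lambda)\big)\ge c'\Lambda^d.\tag{16}$$
Also $\log s=o(S(s))$, by Fatou's lemma.

**Claim.** If $s=s_T\to\infty$, then for each $\varepsilon>0$ and all large $T$,
$$\theta(T)\le(1+\varepsilon)T^dS(s)+C_\varepsilon(T\Lambda)^d.\tag{17}$$

Put $\ell^2=\Lambda^d/s$, so that $\ell^2\operatorname{Cap}(T)=(T\Lambda)^d$. Decompose $f$ into independent fields: $f_*$ with spectrum in $B_\Lambda$, and $f_j$ with spectrum in $\{2^j\Lambda<|\lambda|\le2^{j+1}\Lambda\}$ for $j\ge0$. The series converges almost surely on a countable dense set, which suffices for bounding suprema.

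Apply Lemma 5 to $f_j$ with $\tau_j=C\ell2^{-j\eta/2}$, as permitted by (15), and with $u_j=u_02^{j\eta/4}$. The levels $u_j\tau_j$ sum to at most $C\ell$. The corresponding costs sum to at most $C(T\Lambda)^d$.

Next, $\Lambda^d\le Cs\le e^{CT}$ by Lemma 3(4). So Lemma 6 applies to $f_*$ with a sufficiently large constant $\kappa=\kappa(\varepsilon)$. We have $w^*(\xi)\le CW(|\xi|-\kappa)$. Comparing the sum in (10) with an integral bounds the cost of $\sup_{Q_T}|f_*|\le C\ell$ by
$$\frac{L^d}2\int\log_+\big(sW(|\lambda|-\kappa-1)\big)\,dm+C(T\Lambda)^d .$$
In polar coordinates, shift the radius by $\kappa+1$. Since $(r+\kappa+1)^{d-1}\le(1+\varepsilon)r^{d-1}$ for $r\ge C_\varepsilon$, the integral is at most
$$(1+\varepsilon)\int\log_+(sW(|\lambda|))\,dm+C_\varepsilon\log s\ \le\ 2(1+\varepsilon)S(s)+C_\varepsilon(\Lambda^d+\log s).$$
Add the costs of the independent pieces, apply (1), and rename $\varepsilon$. This proves (17).

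**(a)** Lemma 3 gives $s_T\asymp T^\alpha$. The result follows from (14), (16), (17) and the concavity of $S$. For $W(r)=r^{-\beta}$, scaling gives $S(s)\asymp s^{d/\beta}$.

**(b)** Now (16) gives $\Lambda^d=o(S(s))$. By (15),
$$sS'(s)\le\int\min(1,sw)\,dm\le C\Lambda^d=o(S(s)).$$
Hence $S(cs)\sim S(s)$ for every fixed $c>0$. The bounds (14) and (17) therefore match as $\varepsilon\to0$.

**(c)** We show that
$$ce^{\delta T}\le\operatorname{Cap}(T)\le CTe^{\delta T}.\tag{18}$$
Since $S(s)\asymp s^{1/\beta}$, the result then follows from (8) with $U=1$, and from (16) and (17).

Put $\tau=T/2$ and work on $[-\tau,\tau]$. By the Lie product formula,
$$\cosh\big(\tau\sqrt{\delta^2-\lambda^2}\big)=\tfrac12\operatorname{tr}\exp\left(\tau\begin{pmatrix}i\lambda&\delta\\ \delta&-i\lambda\end{pmatrix}\right)$$
is a limit of Fourier transforms of positive measures on $[-\tau,\tau]$ of mass $\cosh(\tau\delta)$. It is therefore such a transform itself. Its modulus is at most $1$ for $|\lambda|\ge\delta$. This gives the lower bound in (18).

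Conversely, let $\nu$ be any probability measure on $[-\tau,\tau]$. Fix an integer $k\ge\beta/2$, and put
$$F(z)=\hat\nu(z)\Big(\frac{\sin z}z\Big)^k,\qquad y=\frac1{\tau+k},\qquad H(z)=\int_{-y}^yF(z+u)F(-z-u)\,du .$$
The function $H$ is even and entire, of exponential type at most $2/y$. Since $\operatorname{Re}F\ge\frac12$ on $[-y,y]$, we have $H(0)\ge y/2$. For real $x$ with $|x|\ge\delta+y$, we have $|H(x)|\le C\mathcal E(\nu)$.

Thus $z\mapsto H(\sqrt{z^2+(\delta+y)^2})$ is entire, has type at most $2/y$, and is bounded by $C\mathcal E(\nu)$ on $\mathbb R$. The Phragmén–Lindelöf theorem at $z=i(\delta+y)$ gives
$$y/2\le C\mathcal E(\nu)e^{2(\delta+y)/y}\le C'\mathcal E(\nu)e^{\delta T}.$$
This completes the proof of (18). ∎

## 6. Proof of Theorem 5

For the exact constant we need an envelope that is not flat. Its heights are the reciprocals of the coefficients of an extremal non-negative filter, the Dolph–Chebyshev window.

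Put $a=\cos(\delta/2)$, $b=\sin(\delta/2)$ and $K=\{e^{i\lambda}:\delta\le|\lambda|\le\pi\}$. For a real polynomial $q=\sum_{k=0}^nq_kz^k$, let
$$\|q\|_K=\max_K|q|,\qquad \|q\|_\rho^2=\int|q(e^{i\lambda})|^2d\rho=\operatorname{Var}\sum_kq_kf(k).$$
A measure supported on an arc, with almost everywhere positive density there, satisfies the Bernstein–Markov inequality [ST, Theorems 4.1.1 and 3.2.3]:
$$\|q\|_K\le e^{o(n)}\|q\|_\rho\quad\text{uniformly over }\deg q\le n.\tag{19}$$

**Step 1: coefficient bounds.** Consider the Ising transfer matrix
$$M(z)=\frac1a\begin{pmatrix}z&bz\\ b&1\end{pmatrix},\qquad\operatorname{tr}M=\frac{1+z}a,\qquad\det M=z .$$
Its eigenvalues have equal modulus exactly when $z\ne0$ and $(1+z)^2/(a^2z)\in[0,4]$. This means $z\in K$, and there both moduli equal $1$.

Off $K$, the eigenvalue $\zeta(z)$ of larger modulus is analytic and non-zero, with $\zeta(z)\sim z/a$ at infinity. The maximum principle gives $|q(z)|\le\|q\|_K|\zeta(z)|^n$. Entrywise domination of matrices gives $|\zeta(z)|\le\zeta(|z|)$. By Cauchy's estimate,
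$$|q_k|\le\|q\|_K\,e^{nJ(k/n)},\qquad J(x):=\inf_{r>0}\{\log\zeta(r)-x\log r\}.\tag{20}$$
Let $U(y)=\operatorname{arccosh}(a^{-1}\cosh y)$. Then $\log\zeta(e^{2y})=y+U(y)$, so
$$J(x)=\inf_y\{U(y)-(2x-1)y\},\qquad J(0)=J(1)=\log(1/a).\tag{21}$$

**Step 2: one non-negative filter attains all these bounds.** Let $p_n(z)=\operatorname{tr}M(z)^n=\sum_kp_{n,k}z^k$. Then $\|p_n\|_K\le2$. Expand the trace over binary words on a cycle of length $n$, and group the words with $k$ ones by their number $2j$ of changes. This gives $p_{n,0}=p_{n,n}=a^{-n}$ and
$$p_{n,k}=a^{-n}\sum_{j\ge1}\frac nj\binom{k-1}{j-1}\binom{n-k-1}{j-1}b^{2j}\qquad(0<k<n).$$

Let $h_2(u)=-u\log u-(1-u)\log(1-u)$. By Stirling's formula, $\log p_{n,k}=n\tilde J(k/n)+o(n)$ uniformly in $k$, where
$$\tilde J(x)=\log\frac1a+\max_{0\le u\le\min(x,1-x)}\Big\{xh_2\Big(\frac ux\Big)+(1-x)h_2\Big(\frac u{1-x}\Big)+2u\log b\Big\}.$$
The expression in braces extends to a continuous, jointly concave function on the closed triangle. So $\tilde J$ is continuous and concave on $[0,1]$. For $r>0$,
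$$\log\zeta(r)=\lim_n\tfrac1n\log p_n(r)=\max_x\{\tilde J(x)+x\log r\}.$$
Legendre duality gives $\tilde J=J$. Hence
$$p_{n,k}=e^{nJ(k/n)+o(n)}\quad\text{uniformly in }k.\tag{22}$$

**Step 3: the determinant.** Let $\Gamma$ be the covariance matrix of $(f(0),\dots,f(n))$. Then $\det\Gamma=\prod_{k=0}^nd_k^2$, where $d_k$ is the least $\rho$-norm of a monic polynomial of degree $k$.

The monic polynomial $a^kp_k$ gives $d_k\le2\sigma a^k$ for $k\ge1$. Equations (19)–(21) give $d_k\ge a^ke^{-o(k)}$. Therefore
$$\log\det\Gamma=n^2\log a+o(n^2).\tag{23}$$

**Step 4: the probability.** The variable $X=\sum_kp_{n,k}f(k)$ has variance at most $4\sigma^2$. On the persistence event, either $X>n^2$, or $0\le f(k)\le n^2/p_{n,k}$ for every $k$. Bounding the Gaussian density gives
$$e^{-\theta(n)}\le e^{-cn^4}+(\det\Gamma)^{-1/2}\prod_{k=0}^n\frac{n^2}{p_{n,k}} .$$

Conversely, (19) and (20) give, uniformly in $k$,
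$$r_k:=\sqrt{(\Gamma^{-1})_{kk}}=\sup_{q\neq0}\frac{|q_k|}{\|q\|_\rho}\le e^{nJ(k/n)+o(n)}.$$
On the box $\prod_k[0,\,1/((n+1)r_k)]$, the triangle inequality gives $x^{\mathsf T}\Gamma^{-1}x\le1$. Integrating the density over this box,
$$e^{-\theta(n)}\ge e^{-1/2}(2\pi)^{-(n+1)/2}(\det\Gamma)^{-1/2}\prod_{k=0}^n\frac1{(n+1)r_k}.$$
By (22) and (23), the two bounds yield
$$\frac{\theta(n)}{n^2}\longrightarrow\int_0^1J(x)\,dx+\frac12\log a .\tag{24}$$

**Step 5: the integral.** The function $U'(y)=\sinh y/\sqrt{\sinh^2y+b^2}$ increases from $0$ to $1$ on $[0,\infty)$. Let $y(t)$ be its inverse. By (21), $J$ is symmetric about $\frac12$, and $\frac d{dt}J(\frac{1+t}2)=-y(t)$. Integration by parts and Fubini's theorem give
$$\int_0^1J=\log\frac1a+\int_0^1t\,y(t)\,dt=\log\frac1a+\frac12\int_0^\infty\frac{b^2\,dy}{\sinh^2y+b^2}.$$
The substitution $v=\tanh y$ turns the last integral into
$$\int_0^1\frac{b^2\,dv}{b^2+a^2v^2}=\frac ba\arctan\frac ab=\frac{\pi-\delta}2\tan\frac\delta2 .$$
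Inserting this in (24) proves the theorem. ∎
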